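\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bw}{\mathbf w}
\newcommand{\ve}{\varepsilon}
\newcommand{\starsum}{\sideset{}{^*}\sum}

\begin{document}
\title[Moments at special points and the twisted large sieve]{The eighth moment of Maass form $L$-functions at special points and the twisted spectral large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

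\begin{abstract}
Let $u_j$ run over the Hecke--Maass cusp forms for $SL(2,\Z)$, with Laplace eigenvalues $\frac14+t_j^2$. We prove that the harmonically weighted sixth and eighth moments of $L(\frac12+it_j,u_j)$ over $t_j\le T$ have exact orders $T^2(\log T)^9$ and $T^2(\log T)^{16}$. We also determine, up to absolute constants, the norm in the large sieve inequality for the twisted eigenvalues $\lambda_j(n)n^{it_j}$ with $n\le N$ and $T<t_j\le T+M$, for all $N\ge1$ and $1\le M\le T$.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem about a family of $L$-functions is to find the size of its moments. The $2k$-th moment of $\zeta(\frac12+it)$ over $[0,T]$ is expected to have order $T(\log T)^{k^2}$, and the model of Keating and Snaith \cite{KS} suggests the same exponent $k^2$ for every family with unitary symmetry. High moments come within reach when the family is large compared with its conductors. The classical example is that of the primitive Dirichlet characters of conductor at most $Q$, for which Huxley \cite{Hu} bounded the sixth and eighth moments by $O(Q^2(\log Q)^9)$ and $O(Q^2(\log Q)^{16})$.

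There is a family on $GL(2)$ with the same proportions. Let $\{u_j\}$ be an orthonormal basis of Hecke--Maass cusp forms for $SL(2,\Z)$, each even or odd, with Laplace eigenvalues $s_j(1-s_j)$, where $s_j=\frac12+it_j$ and $t_j>0$. Write
\[
u_j(x+iy)=\rho_j\sqrt y\sum_{n\ne0}\lambda_j(n)K_{it_j}(2\pi|n|y)e(nx),\qquad \omega_j=\frac{|\rho_j|^2}{\cosh\pi t_j},
\]
where $\lambda_j(n)$, $n\geq 1$, are the Hecke eigenvalues, and let $L(s,u_j)=\sum_{n\ge1}\lambda_j(n)n^{-s}$. The number of forms with $t_j\le T$ has order $T^2$, while the conductor of $L(s,u_j)$ at the \emph{special point} $s=s_j$ has order only $t_j$. These points occur in the Phillips--Sarnak theory of deformations of cusp forms, and in that connection Deshouillers and Iwaniec \cite{DI} began the study of the inequality
\begin{equation}\label{LS}
\sum_{T<t_j\le T+M}\omega_j\Big|\sum_{n\le N}a_n\lambda_j(n)n^{it_j}\Big|^2\le\Delta\sum_{n\le N}|a_n|^2 .
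\end{equation}
Let $\Delta(T,M,N)$ be the least $\Delta$ for which \eqref{LS} holds for all complex $a_n$. They proved that $\Delta(T,T,N)\ll(T^2+N^2)(TN)^\ve$, which bounds the fourth moment of $L(s_j,u_j)$ by $T^{2+\ve}$. Luo \cite{Lu1} replaced $N^2$ by $T^{3/2}N^{1/2}+N^{5/4}$, and so obtained $T^{9/4+\ve}$ and $T^{5/2+\ve}$ for the sixth and eighth moments. The bound $T^{2+\ve}$ was reached by Young \cite{Yo} for the sixth moment and by Chandee and Li \cite{CL} for the eighth. For later work on the related Rankin--Selberg moments, see \cite{Qi,QQ1,X}. Our first result removes the factor $T^\ve$ and gives the exact order.

\begin{theorem}\label{main}
For $k\in\{1,2,3,4\}$ and all large $T$, we have
\[
\sum_{t_j\le T}\omega_j\,|L(\tfrac12+it_j,u_j)|^{2k}\asymp T^2(\log T)^{k^2}.
\]
\end{theorem}

\begin{remark}
The substance of the theorem is the upper bound for $k=3,4$. The lower bound follows from the method of Rudnick and Soundararajan \cite{RS}. We do not obtain an asymptotic formula.
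\end{remark}

The same method settles the size of $\Delta(T,M,N)$. The local large sieve of Luo \cite{Lu2} and Jutila \cite{Ju} gives the bound $M(T+N)(TN)^\ve$. Recently Qi and Qiao \cite{QQ2} improved on this for $M>\sqrt T$ and $N>T^2/M$. Up to a factor $N^\ve$, their bound is $T\sqrt{MN}$ for $N\le M^3$, $TN^{2/3}$ for $M^3<N\le T^3$, and $N$ for $N>T^3$. In particular it replaces Luo's term $N^{5/4}$ by $N$. They left open whether any improvement is possible for $M\le\sqrt T$.

\begin{theorem}\label{sieve}
For all large $T$, uniformly for $1\le M\le T$ and $N\ge1$, we have
\[
\Delta(T,M,N)\asymp MT+N+\min\big(MN,\;T\sqrt{MN}\big).
\]
\end{theorem}

\begin{remark}
Thus $\Delta(T,M,N)=o(M(T+N))$ precisely when $M\to\infty$ and $MN/T^2\to\infty$. There is no barrier at $M=\sqrt T$, which answers the question of Qi and Qiao. The theorem also saves a power over their bound in the interior of the range $M^3<N<T^3$.
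\end{remark}

\begin{remark}
For $M=T$ the theorem says that $\Delta\asymp T^2+T^{3/2}N^{1/2}+N$, so Luo's middle term cannot be removed. Iwaniec and Li \cite{IL} discovered a bias of this kind for cusp forms on $\Gamma_1(q)$, and Young \cite[\S7]{Yo} raised the question of whether one is present here. As in \cite{IL}, our extremal sequences are built from Kloosterman sums.
\end{remark}

\subsection{Sketch of the proofs}
The earlier bounds start from the Kuznetsov formula. Our upper bounds use no trace formula. In the line model of the representation generated by $u_j$, the $n$-th Fourier coefficient is naturally $\lambda_j(n)|n|^{it_j}$. Hence the dual of \eqref{LS} asks for the mean square of a single cuspidal function $F$ on $SL(2,\Z)\backslash SL(2,\R)$ along a closed horocycle of length $N$. This function varies slowly on boxes of dimensions $1\times M^{-1}\times T^{-1}$. The number of visits of the horocycle to such a box is a count of lattice points in a rectangle. The count is abnormally large only near the cusp, and there we use the vanishing of the constant term of $F$. This gives the upper bound in Theorem \ref{sieve}. The use of horocycles to bound Fourier coefficients is classical (see \cite[Chap.~3]{Iw}), and the use of test vectors and positivity to bound spectral averages goes back to Bernstein and Reznikov \cite{BR}.

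The eighth moment requires $N=T^2$, where Theorem \ref{sieve} shows that any bound for general sequences loses $T^{1/2}$. We therefore examine the excursions into the cusp, which correspond to major arcs about rationals $a/q$. The loss turns out to come only from the \emph{variance} over $a$ of the exponential sum with coefficients $a_n$. For divisor-like coefficients this variance is controlled by moments of Dirichlet $L$-functions. The principal characters do not occur in it, so no polar terms have to be evaluated.

\subsection{Notations and conventions}
Throughout, $k\in\{1,2,3,4\}$. We write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(\xi x)\,dx$. The $k$-fold divisor function is $d_k$, Euler's function is $\varphi$, the Kloosterman sum is $S(m,n;c)$, and $r_q(m)=S(m,0;q)$. A star restricts a sum to reduced residues or to primitive characters. For $Q\ge2$ we abbreviate
\[
\sum_{\chi\sim Q}=\sum_{Q\le q<2Q}\frac q{\varphi(q)}\starsum_{\chi\bmod q}.
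\]
We fix a smooth even function $\psi$ with $0\le\psi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. A family of Schwartz functions is \emph{bounded} if every Schwartz seminorm is bounded on it, and implied constants may depend on these bounds. We freely use the estimates $\lambda_j(n)\ll|n|$ and $\sum_{n\le x}d_k(n)^2\asymp x(\log 2x)^{k^2-1}$.

\section{Preliminaries}

\subsection{Results on automorphic forms}
Let $\X=SL(2,\Z)\backslash SL(2,\R)$ and
\[
\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
\bar\bn(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad
\bw_q=\begin{pmatrix}0&-1/q\\q&0\end{pmatrix}.
\]
If $(a,q)=1$, multiplication on the left by a matrix of $SL(2,\Z)$ with bottom row $(q,-a)$ shows that
\begin{equation}\label{flip}
\bn(a/q)=\bn(-\bar a/q)\bw_q\quad\text{in }\X.
\end{equation}
Let $E,H,Y$ denote differentiation at $s=0$ of right translation by $\bn(s)$, $\ba(e^s)$, $\bar\bn(s)$ respectively. The principal series representation $\pi_t$ acts unitarily on $L^2(\R)$ by
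\[
\pi_t\begin{pmatrix}a&b\\c&d\end{pmatrix}f(x)=|a-cx|^{-1+2it}f\Big(\frac{dx-b}{a-cx}\Big).
\]
Schwartz functions are smooth vectors. Differentiating this formula, we find that $E,H,Y$ send $\phi=\hat f$ to
\begin{equation}\label{ops}
2\pi i\xi\phi,\qquad(\tfrac12+it)\phi+\xi\phi',\qquad-\tfrac1{2\pi i}\big((1+2it)\phi'+\xi\phi''\big).
\end{equation}

\begin{lemma}[\textbf{The line model}]\label{line}
There are equivariant linear maps $I_j$ from the smooth vectors of $\pi_{t_j}$ to smooth cuspidal functions on $\X$, with mutually orthogonal images, such that $\|I_jf\|_2/\|f\|_2$ is an absolute constant and, for Schwartz $f$,
\begin{equation}\label{fourier}
I_jf(\bn(x)\ba(y))=\sqrt{\omega_jy}\sum_{n\ne0}\lambda_j(n)|ny|^{it_j}\hat f(ny)e(nx).
\end{equation}
\end{lemma}
\begin{proof}
This is standard (see \cite[Chap.~2]{Bu}, and compare \cite{MS}), and we only check the normalization. Put $t=t_j$. The forms $u_j$ generate mutually orthogonal copies of the representations $\pi_{t_j}$. Take the embedding which sends $f_0(x)=(1+x^2)^{-1/2+it}$, of norm $\sqrt\pi$, to $u_j$. By the uniqueness of Whittaker functionals, the $n$-th Fourier coefficient of the image of $f$ at height $y$ is $c_ny^{1/2+it}\hat f(ny)$ for some constant $c_n$. Since
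\[
\hat f_0(\xi)=\frac{2\pi^{1/2-it}}{\Gamma(\frac12-it)}|\xi|^{-it}K_{it}(2\pi|\xi|),
\]
we have $c_n=c_1\lambda_j(n)|n|^{it}$ and $|c_1|^2=\omega_j/4$. Now multiply the embedding by $\sqrt{\omega_j}/c_1$.
\end{proof}

\begin{lemma}[\textbf{The Kuznetsov formula}]\label{kuz}
Let $h$ be even, entire and rapidly decreasing in horizontal strips. Put $\tau_t(n)=\sum_{ab=n}(a/b)^{it}$ and $g(t)=t\tanh(\pi t)h(t)$. For $m,n\ge1$,
\[
\sum_j\omega_jh(t_j)\lambda_j(m)\lambda_j(n)+\frac1\pi\int_\R\frac{h(t)\tau_t(m)\tau_t(n)}{|\zeta(1+2it)|^2}dt
=\frac{\delta_{m,n}}{\pi^2}\int_\R g(t)\,dt+\sum_{c\ge1}\frac{S(m,n;c)}c\check h\Big(\frac{4\pi\sqrt{mn}}c\Big),
\]
where $\check h(x)=\frac{2i}\pi\int_\R J_{2it}(x)h(t)\,t\,dt/\cosh\pi t$. Moreover,
\begin{equation}\label{bessel}
\check h(x)\ll\|\hat g\|_1\qquad\text{and}\qquad\check h(x)\ll x^{2\sigma}\int_\R|h(t-i\sigma)|(1+|t|)^{1-2\sigma}dt.
\end{equation}
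Here we may take $\sigma=\frac13$, and also $\sigma=1$ if $h(i/2)=0$.
\end{lemma}
\begin{proof}
For the formula, see \cite[Theorem 1]{Ku}. The first bound follows from
\[
J_{2it}(x)-J_{-2it}(x)=\frac2{\pi i}\sinh(\pi t)\int_\R\cos(x\cosh r)\cos(2tr)\,dr.
\]
For the second, move the contour to $\Im t=-\sigma$ and use $J_\nu(x)\ll x^{\Re\nu}/|\Gamma(\nu+\frac12)|$, which follows from Poisson's integral.
\end{proof}

We shall use this together with the Weil bound $|S(m,n;c)|\le d_2(c)(m,n,c)^{1/2}c^{1/2}$ and the estimate $1/\zeta(1+it)\ll\log(2+|t|)$.

\begin{lemma}\label{weyl}
Let $T$ be large and $1\le M\le T/100$. Then $\sum_{T<t_j\le T+M}\omega_j\gg MT$. Also $\omega_j\sum_{n\le N}\lambda_j(n)^2\gg N$ whenever $t_j\le2T$ and $N\ge T^2$.
\end{lemma}
\begin{proof}
In Lemma \ref{kuz} take $m=n=1$ and
\[
h(t)=\sum_\pm h_0\Big(\frac{2t\pm(2T+M)}M\Big),\qquad h_0(v)=(1-v^2)e^{-v^2}.
\]
For $t>0$ this lies below the indicator function of $(T,T+M]$. Since $\int h_0>0$, the diagonal term is $\gg MT$. The continuous spectrum gives $O(M\log^2T)$, and the Kloosterman sums give $O(MT^{1/3})$ by \eqref{bessel} with $\sigma=\frac13$.

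For the second claim, recall that $\sum\lambda_j(n)^2n^{-s}=\zeta(s)L(s,\mathrm{sym}^2u_j)/\zeta(2s)$, that $\omega_jL(1,\mathrm{sym}^2u_j)$ is an absolute constant, and that $\omega_j\ll t_j^\ve$ by \cite{HL}. Apply Mellin inversion and use the convexity bound on $\Re s=\frac12$. This gives
\[
\omega_j\sum_{n\ge1}\lambda_j(n)^2\psi(n/N)=cN+O(N^{1/2}T^{1/2+\ve})
\]
with an absolute constant $c>0$.
\end{proof}

\subsection{Results from analysis}
We shall use the elementary inequality
\begin{equation}\label{sob}
|f(x)|\le\frac1{|I|}\int_I|f|+\int_I|f'|\qquad(x\in I),
\end{equation}
valid for a $C^1$ function on an interval $I$, and the following two lemmas.

\begin{lemma}[\textbf{The large sieve for characters}]\label{gal}
For $Q\ge2$ and $V\ge1$,
\[
\sum_{\chi\sim Q}\Big|\sum_{n\le Z}a_n\chi(n)\Big|^2\ll(Q^2+Z)\sum_n|a_n|^2,\qquad
\sum_{\chi\sim Q}\int_{-V}^V\Big|\sum_na_n\chi(n)n^{it}\Big|^2dt\ll\sum_n(Q^2V+n)|a_n|^2.
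\]
\end{lemma}
\begin{proof}
See \cite[Theorem 7.13]{IK} and \cite{Ga}.
\end{proof}

\begin{lemma}[\textbf{Stationary phase}]\label{stat}
Let $\Theta$ be real and smooth on an interval $I$ of length at most $1$, with $|\Theta''|\asymp T$ and $\Theta^{(3)},\Theta^{(4)}\ll T$. Suppose that $\Theta'(v_0)=0$ at a point $v_0\in I$ at distance at least $\delta$ from both ends. Then
\[
\Big|\int_Ie^{i\Theta(v)}dv\Big|=\sqrt{2\pi/|\Theta''(v_0)|}+O\big((T\delta)^{-1}\big).
\]
\end{lemma}
\begin{proof}
See \cite[Lemma 3.4]{GK}.
\end{proof}

\section{Initial reduction and the main propositions}

The Hecke relations write $\lambda_j(m_1)\cdots\lambda_j(m_k)$ as a combination of the $\lambda_j(n)$ with $nl^2=m_1\cdots m_k$, with non-negative coefficients independent of $j$. Collecting terms, we obtain
\begin{equation}\label{power}
L(s,u_j)^k=\sum_{n,l\ge1}\frac{A(n,l)\lambda_j(n)}{(nl^2)^s},\qquad A(n,l)\ge0.
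\end{equation}

\begin{lemma}\label{coef}
We have $A(n,1)=d_k(n)$ and $A(n,l)\le d_k(n)d_k(l)^2$. For all $d,l\geq1$ there are numbers $g_{d,l}(h)$ such that
\[
A(dn,l)=\sum_{hm=n}g_{d,l}(h)d_k(m),\qquad\sum_h|g_{d,l}(h)|\ll(dl)^\ve.
\]
\end{lemma}
\begin{proof}
The function $A$ is multiplicative in the pair $(n,l)$. Put $\nu_i=\binom{i+k-1}{k-1}=d_k(p^i)$ and $\nu_{-1}=0$. Comparing the coefficients of the powers of the Satake parameter in \eqref{power} gives
\[
A(p^a,p^b)=\nu_{a+b}\nu_b-\nu_{a+b+1}\nu_{b-1}.
\]
The first two claims follow. The right side is a polynomial in $a$ of degree less than $k$. Hence $(1-x)^k\sum_{a\ge0}A(p^{a+i},p^b)x^a$ is a polynomial in $x$ of degree less than $k$. Its coefficients are $O((1+i+b)^6)$, and it equals $1$ when $i=b=0$. Take the product over the primes, with $p^i\|d$ and $p^b\|l$.
\end{proof}

Let $N\ge1$, and let $\alpha(n,l)$ be an absolutely summable real sequence indexed by $n\ge1$ and $1\le l\le\sqrt N$. We put
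\[
y_l=\frac{l^2}N,\qquad S_l(x)=\sum_{n\ge1}\alpha(n,l)e(nx),\qquad\eta=\eta_l(q,\beta)=\frac{q\,|y_l+i\beta|}{\sqrt{y_l}},
\]
and we define a mean and a variance by
\[
S_l^\circ(q,\beta)=\frac1{\varphi(q)}\starsum_{a\bmod q}S_l\Big(\frac aq+\beta\Big),\qquad
\V_l(q,\beta)=\starsum_{a\bmod q}\Big|S_l\Big(\frac aq+\beta\Big)-S_l^\circ(q,\beta)\Big|^2.
\]
Finally, let
\begin{equation}\label{energy}
\mathcal E(\alpha)=\sum_{n,l}d_2(l)^2\alpha(n,l)^2+\sum_{l,q}\int_{\eta\le1/2}\V_l(q,\beta)\frac{d\beta}\eta.
\end{equation}

\begin{proposition}[\textbf{The first main proposition}]\label{first}
Let $1\le N\le T^2$, and let $(\phi_j)$ be a bounded family of smooth functions supported in $[-1,1]$. Then
\[
\sum_{t_j\le T}\omega_j\Big|\sum_{n,l}\alpha(n,l)\lambda_j(n)(nl^2)^{it_j}\phi_j\Big(\frac{nl^2}N\Big)\Big|^2\ll T^2\,\mathcal E(\alpha).
\]
\end{proposition}

\begin{proposition}[\textbf{The second main proposition}]\label{second}
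If $\alpha(n,l)=A(n,l)(nl^2)^{-1/2}e^{-2\pi nl^2/N}$, then $\mathcal E(\alpha)\ll(\log2N)^{k^2}$.
\end{proposition}

\begin{proposition}\label{third}
Let $h_T(t)=T^{-2}(t^2+\frac14)e^{-t^2/T^2}$. For large $T$,
\[
\sum_j\omega_jh_T(t_j)|L(s_j,u_j)|^{2k}\gg T^2(\log T)^{k^2}.
\]
\end{proposition}

These are proved in \S\ref{S5}, \S\ref{S6} and \S\ref{S7}.

\subsection{Proof of Theorem \ref{main}}
For the upper bound it is enough to treat $T/2<t_j\le T$. The gamma factor of $L(s,u_j)$ is $\gamma_j(s)=\pi^{-s}\prod_\pm\Gamma(\frac12(s+\delta_j\pm it_j))$, where $\delta_j\in\{0,1\}$. We apply the approximate functional equation \cite[Theorem 5.3]{IK} to \eqref{power} at $\bar s_j$. Its two sums have the same modulus, so
\[
|L(s_j,u_j)|^k\le2\Big|\sum_{n,l}\frac{A(n,l)\lambda_j(n)}{(nl^2)^{1/2-it_j}}W_j\Big(\frac{nl^2}{T^{k/2}}\Big)\Big|,\qquad
W_j(\xi)=\frac1{2\pi i}\int_{(2)}\Big(\frac{\gamma_j(\bar s_j+w)}{\gamma_j(\bar s_j)T^{w/2}}\Big)^k\frac{e^{w^2}}{\xi^{w}}\frac{dw}w.
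\]
By Stirling's formula, the quotient in brackets is holomorphic and $O(e^{O(|w|)})$ for $-\frac14\le\Re w\le2$. Hence, for every $\nu\ge0$,
\[
\xi^\nu W_j^{(\nu)}(\xi)\ll_\nu\xi^{-2},\qquad\xi^\nu(W_j-1)^{(\nu)}(\xi)\ll_\nu\xi^{1/4}.
\]
Apply the partition of unity $\sum_K(\psi(\xi/K)-\psi(2\xi/K))$, $K\in2^\Z$, to $W_j-\psi$. For $\xi>0$ this gives
\[
W_j(\xi)=\psi(\xi)+\sum_K\min(K^{1/4},K^{-2})\,\psi_{j,K}(\xi/K),
\]
where the $\psi_{j,K}$ form a bounded family supported in $[\frac14,1]$.

For the $K$-th term put $N=KT^{k/2}$. The corresponding sum over $n,l$ is empty unless $N\ge1$. We use Propositions \ref{first} and \ref{second} with $\phi_j(\xi)=\psi_{j,K}(\xi)e^{2\pi\xi}$ (and $\phi_j=0$ for the other $j$), and with $T\max(1,\sqrt K)$ in place of $T$. This is permitted because $k\le4$. The term $\psi$ is treated in the same way, with $K=1$. By Minkowski's inequality, the square root of the moment is
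\[
\ll T\sum_K\min(K^{1/4},K^{-3/2})\big(\log(2+KT^2)\big)^{k^2/2}\ll T(\log T)^{k^2/2}.
\]
This proves the upper bound. It also shows that, for a large constant $C$, the terms with $t_j>CT$ contribute less than half of the lower bound in Proposition \ref{third}. Since $h_T\ll1$, the lower bound in the theorem follows on replacing $T$ by $T/C$. \qed

\section{Passage to closed horocycles}\label{S4}

Let $1\le M\le T$ and $N\geq1$. Take a bounded family of Schwartz functions $\phi_j=\hat f_j$ and numbers $b_j$ supported on $|t_j-T|\le M$, with $\sum|b_j|^2=1$. Put $F=\sum_jb_jI_jf_j$. By \eqref{fourier},
\begin{equation}\label{Bl}
B_l(x):=y_l^{-1/2}F(\bn(x)\ba(y_l))=\sum_{n\ne0}B(n,l)e(nx),\qquad
B(n,l)=\sum_jb_j\sqrt{\omega_j}\,\lambda_j(n)|ny_l|^{it_j}\phi_j(ny_l).
\end{equation}
Let $\D_r$ be the set of products of at most $r$ of the operators $E$, $(H-iT)/M$ and $Y/T$, the identity included. By \eqref{ops} and Lemma \ref{line},
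\begin{equation}\label{norms}
\|DF\|_2\ll1\qquad(D\in\D_3).
\end{equation}

For $g\in\X$, let $\Lambda_g=\Z^2g$ be the associated unimodular lattice of row vectors, and let $\Lambda_g^*$ be the set of its primitive vectors. For a function $\Phi$ on $\X$ and $u=(u_1,u_2)\ne0$, put
\[
P_\Phi(u)=\int_0^1|\Phi(\bn(x)g)|^2dx,
\]
where $g\in SL(2,\R)$ is any matrix with bottom row $u$. We normalize Haar measure as $dx\,du$. Unfolding gives, for measurable $\mathcal U\subset\R^2$,
\begin{equation}\label{unfold}
\int_{\mathcal U}P_\Phi(u)\,du=\int_\X|\Phi(g)|^2\,\#(\Lambda_g^*\cap\mathcal U)\,dg.
\end{equation}
If $g$ has bottom row $u$, then conjugation by $g$ turns differentiation along $\bn(x)g$ into the operator $u_2^2E+2u_1u_2H-u_1^2Y$. Therefore
\begin{equation}\label{along}
\int_0^1|\partial_x\Phi(\bn(x)g)|^2dx\ll\big(u_2^2+T|u_1||u|\big)^2\sum_{D\in\D_1}P_{D\Phi}(u).
\end{equation}
Finally, let
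\[
\Omega=\Big\{\ba(e^s)\bar\bn(z):0\le s\le\frac1M,\ 0\le z\le\frac1T\Big\},\qquad
R=\Big[0,\frac{\sqrt N}T\Big]\times\Big[\sqrt N-\frac{\sqrt N}{2M},\sqrt N\Big].
\]

\begin{lemma}\label{thick}
Let $\mathfrak m\subset\R/\Z$ and $\X'\subset\X$ be measurable, and suppose that $\bn(x)\ba(y_l)\Omega\subset\X'$ for all $x\in\mathfrak m$. Then
\[
\int_{\mathfrak m}|B_l(x)|^2dx\ll MT\sum_{D\in\D_2}\int_{\X'}|DF(g)|^2\,\#(\Lambda_g^*\cap l^{-1}R)\,dg.
\]
\end{lemma}
\begin{proof}
Apply \eqref{sob} to $s\mapsto e^{-iTs}F(g\ba(e^s))$, and then again in the direction $\bar\bn(z)$. By Cauchy's inequality,
\[
|F(g)|^2\ll MT\sum_{D\in\D_2}\int_0^{1/M}\!\!\int_0^{1/T}|DF(g\ba(e^s)\bar\bn(z))|^2dz\,ds.
\]
For $g=\bn(x)\ba(y_l)$, the matrix in the integrand has bottom row $u=y_l^{-1/2}e^{-s/2}(z,1)\in l^{-1}R$, and $du=\frac12y_l^{-1}e^{-s}ds\,dz$. Divide by $y_l$, integrate over $x$, and apply \eqref{unfold} to $DF\cdot\mathbf 1_{\X'}$.
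\end{proof}

\section{Excursions into the cusp and the proof of Proposition \ref{first}}\label{S5}

\subsection{A lemma on Ramanujan sums}
The following estimate is the reason why the means $S_l^\circ$ cause no loss.

\begin{lemma}\label{ram}
Let $c\ge1$ and $G(m)=\sum_{ql=c}z_lr_q(m)$, with complex $z_l$. For every $Z>0$,
\[
\sum_{0<|m|\le Z}|G(m)|^2\ll Z\sum_{ql=c}d_2(l)^2\varphi(q)|z_l|^2.
\]
\end{lemma}
\begin{proof}
Since $G(m)$ depends only on $(m,c)$, the left side is at most $2Z\mathcal Q$, where $\mathcal Q=\sum_{d|c}|G(d)|^2/d$. We claim that
\[
\mathcal Q\le\prod_{p|c}\Big(1+\frac2{(p-1)^2}\Big)\sum_{ql=c}d_2(l)^2\varphi(q)|z_l|^2.
\]
Both sides are positive semidefinite Hermitian forms in $(z_l)$, and both are tensor products over the prime powers exactly dividing $c$. So we may assume that $c>1$ is a power of $p$.

Now $G$ is the Fourier transform of the function $f(x)=z_{(x,c)}$ on $\Z/c\Z$. For each divisor $d<c$ there are $(1-1/p)c/d$ classes $m$ with $(m,c)=d$. By Parseval's identity,
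\[
\mathcal Q=\|f\|^2+\frac1{p-1}\min_{z\in\mathbb C}\|f-z\|^2,\qquad\|f\|^2=\sum_{ql=c}\varphi(q)|z_l|^2.
\]
The claim follows, since $\|f-z_1\|^2\le2\sum_{l>1}\varphi(q)|z_l|^2+2\varphi(c)|z_1|^2/(p-1)$.
\end{proof}

\subsection{The minor arcs}
We use \S\ref{S4} with $M=T$. By duality it suffices to show that
\begin{equation}\label{goal}
\sum_{n,l}\alpha(n,l)B(n,l)=\sum_{l\le\sqrt N}\int_0^1B_l(x)\overline{S_l(x)}\,dx\ll T\,\mathcal E(\alpha)^{1/2}.
\end{equation}
The lattice attached to $\bn(x)\ba(y_l)$ consists of the vectors $(q\sqrt{y_l},(qx-a)/\sqrt{y_l})$ with $a,q\in\Z$. The non-zero ones with $q=0$ have length at least $1$. For $q\ge1$ and $x=a/q+\beta$, the length is $\eta_l(q,\beta)$. We call the sets $\{a/q+\beta:\eta\le\frac12\}$, with $(a,q)=1$, the major arcs. A unimodular lattice has at most one pair $\pm u$ of primitive vectors of length at most $\frac12$. Hence for each $l$ these arcs are disjoint in $\R/\Z$. Let $\mathfrak m_l$ be their complement.

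If $x\in\mathfrak m_l$ and $g\in\bn(x)\ba(y_l)\Omega$, then every non-zero vector of $\Lambda_g$ has length $\gg1$. Since $N\le T^2$, the rectangle $R$ has bounded diameter. For such $g$ we therefore have
\[
\sum_{l'\ge1}\#(\Lambda_g^*\cap l'^{-1}R)=\#(\Lambda_g\cap R)\ll1.
\]
Lemma \ref{thick} and \eqref{norms} now give $\sum_l\int_{\mathfrak m_l}|B_l|^2\ll T^2$. By Cauchy's inequality, the contribution of the minor arcs to \eqref{goal} is acceptable.

\subsection{The major arcs}
Put $c=ql$ and
\[
u=(u_1,u_2)=\Big(\frac c{\sqrt N},\frac{q\beta}{\sqrt{y_l}}\Big),\qquad
g_u=\bw_q\bn(\beta)\ba(y_l)=\begin{pmatrix}0&-1/u_1\\u_1&u_2\end{pmatrix}.
\]
Then $|u|=\eta$, and \eqref{flip} gives $B_l(a/q+\beta)=y_l^{-1/2}F(\bn(-\bar a/q)g_u)$. Since $F$ is cuspidal, we can write $F(\bn(x)g_u)=\sum_{m\ne0}F_m(u)e(mx)$. We change the variable from $\beta$ to $u_2$ and collect the pairs $(q,l)$ with the same product. The contribution of the major arcs to \eqref{goal} becomes
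\[
\mathcal M=\sum_{c\ge1}\int_{|u|\le1/2}\sum_{m\ne0}F_m(u)\overline{G_m(u)}\,du_2,\qquad
G_m(u)=\sum_{ql=c}\frac1q\starsum_{a\bmod q}S_l\Big(\frac aq+\beta\Big)e\Big(\frac{m\bar a}q\Big),
\]
where $\beta=u_2\sqrt{y_l}/q$ in each term.

Let $K=Tu_1|u|$. As $Tu_1\ge1$, we have $u_2^2\le K$, and so \eqref{along} gives
\begin{equation}\label{Fm}
\sum_{m\neq0}\Big(1+\frac{m^2}{K^2}\Big)|F_m(u)|^2\ll\sum_{D\in\D_1}P_{DF}(u).
\end{equation}
Split $G_m=G_m'+G_m''$ according to $S_l=S_l^\circ+(S_l-S_l^\circ)$. Lemma \ref{ram} applies to $G'_m$, with $z_l=S_l^\circ(q,\beta)/q$. The fractions $\bar a/q$ are distinct elements of $c^{-1}\Z/\Z$, so
\[
\sum_{m\bmod c}|G_m''|^2=c\sum_{ql=c}q^{-2}\V_l(q,\beta).
\]
Also $c/K=\sqrt N/(T|u|)\le1/\eta$. Treating $|m|\le K$ and the dyadic ranges beyond it separately, we obtain
\begin{equation}\label{Gm}
\sum_{m\ne0}\frac{|G_m(u)|^2}{1+m^2/K^2}\ll K\sum_{ql=c}\frac{Z_l(q,\beta)}{q^2},\qquad
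Z_l(q,\beta)=d_2(l)^2\starsum_{a\bmod q}\Big|S_l\Big(\frac aq+\beta\Big)\Big|^2+\frac{\V_l(q,\beta)}\eta.
\end{equation}
Note that $K/u_1=T|u|$ and $u_1q^{-2}du_2=d\beta$. Thus Cauchy's inequality, \eqref{Fm} and \eqref{Gm} give
\[
|\mathcal M|^2\ll\Big(T\sum_{D\in\D_1}\sum_c\int_{|u|\le1/2}|u|P_{DF}(u)\,du_2\Big)\Big(\sum_{l,q}\int_{\eta\le1/2}Z_l(q,\beta)\,d\beta\Big).
\]
The second factor is at most $\mathcal E(\alpha)$, by Parseval's identity and the disjointness of the arcs. It remains to show that, for $\Phi\in\D_1F$,
\begin{equation}\label{lines}
\sum_c\int_{|u|\le1/2}|u|P_\Phi(u)\,du_2\ll T.
\end{equation}

On functions of the bottom row, $E$, $2H$ and $Y$ act as $u_1\partial_2$, $u_1\partial_1-u_2\partial_2$ and $u_2\partial_1$. Hence $|u|^2\partial_1=u_2E+2u_1H+u_2Y$. Differentiating under the integral which defines $P_\Phi$, we get
\[
\partial_1\big(|u|P_\Phi(u)\big)\ll T\sum_{D\in\D_1}P_{D\Phi}(u).
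\]
For $u_2\neq0$, apply \eqref{sob} in the first variable on each interval $[(c-1)/\sqrt N,c/\sqrt N]$, and recall that $\sqrt N\le T$. The left side of \eqref{lines} is then
\[
\ll T\sum_{D\in\D_1}\iint_{|u|\le1/2}P_{D\Phi}(u)\,du\le2T\sum_{D\in\D_1}\|D\Phi\|_2^2\ll T,
\]
by \eqref{unfold} and \eqref{norms}. This proves Proposition \ref{first}. \qed

\section{Estimation of the variance and the proof of Proposition \ref{second}}\label{S6}

\subsection{Two mean value estimates}
The first is a form of Huxley's theorem \cite{Hu}. We need the smaller power of the logarithm in the second term, so we give the proof, which uses Ramachandra's method \cite{Ra}.

\begin{lemma}\label{hux}
For $Q\ge2$ and $V\ge1$,
\[
\sum_{\chi\sim Q}\int_{V\le1+|t|<2V}|L(\tfrac12+it,\chi)|^{2k}dt\ll Q^2V(\log QV)^{k^2}+Q^2V^2(\log QV)^{k^2-1}.
\]
\end{lemma}
\begin{proof}
Put $Z=(QV)^{k/2}$, and write the functional equation as $L(s,\chi)^k=\Psi(s)L(1-s,\bar\chi)^k$. For $s=\frac12+it$ and $-\frac34\le\Re w\le\frac14$, the function $\Psi(s+w)Z^w$ is holomorphic and $O(Z^{-\Re w}(1+|w|)^3)$. By Mellin inversion,
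\[
L(s,\chi)^k=\sum_n\frac{d_k(n)\chi(n)}{n^s}e^{-n/Z}-\frac1{2\pi i}\int_{(-3/4)}\Psi(s+w)\sum_n\frac{d_k(n)\bar\chi(n)}{n^{1-s-w}}\Gamma(w)Z^wdw.
\]
For the terms $n\le Z$, move the contour to $\Re w=\frac14$, past the pole at $0$. Then $|L(s,\chi)|^k$ is bounded by two expressions of the form $|\sum_n\xi_nd_k(n)\chi(n)n^{-s}|$, together with two integrals of such expressions against rapidly decreasing weights in $w$. In each of them $\xi_n$ is independent of $\chi$ and $t$, and $\xi_n\ll\min(1,(Z/n)^{3/4})$. Lemma \ref{gal} bounds the mean square by $O(Q^2V(\log2Z)^{k^2}+Z(\log2Z)^{k^2-1})$. Finally, $Z\le Q^2V^2$.
\end{proof}

For $\Re z>0$, put $\Sigma(\chi,z)=\sum_nd_k(n)\chi(n)n^{-1/2}e^{-2\pi nz}$.

\begin{lemma}\label{add}
Let $Q\ge2$, $U\ge1$, $y>0$ and $\LL\ge\log QU$. Then
\[
\sum_{\chi\sim Q}\int_{U\le|1-i\theta|<2U}|\Sigma(\chi,y(1-i\theta))|^2d\theta\ll Q^2U\LL^{k^2}\log^2\Big(2U+\frac1{Q^2y}\Big)+Q^2U^2\LL^{k^2-1}.
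\]
\end{lemma}
\begin{proof}
Put $w=1-i\theta$, $z=yw$ and $z_0=y+Q^{-2}$. Apply Lemma \ref{gal} to $n\le Q^2$ and to the dyadic ranges beyond it. This gives $\sum_{\chi\sim Q}|\Sigma(\chi,z_0)|^2\ll Q^2\LL^{k^2}$, which is acceptable. Next, let $\ell(t)=(2\pi)^{-it}L(\frac12+it,\chi)^k$. The pole of the gamma function at $0$ cancels in the difference, and so
\[
\Sigma(\chi,z)-\Sigma(\chi,z_0)=\frac1{2\pi}\int_\R\ell(t)\Gamma(it)\big(z^{-it}-z_0^{-it}\big)dt.
\]
For $|t|\le1$ the kernel is $\ll|\log(z/z_0)|\ll\log(2U+1/(Q^2y))$. For $|t|>1$ the term $\Gamma(it)z_0^{-it}$ decays exponentially. Both of these parts are acceptable by Cauchy's inequality and Lemma \ref{hux}.

It remains to treat $J(\theta)=\int_I\ell(t)\Gamma(it)z^{-it}dt$ for sets $I\subset\{|t|>1\}$. For $\sigma\in\{\frac12,2\}$ and bounded $I$, we have
\[
w^{-\sigma}J(\theta)=\int_0^\infty\kappa(x)x^{\sigma-1}e^{-x}e^{i\theta x}dx,\qquad
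\kappa(x)=\int_I\ell(t)\frac{\Gamma(it)}{\Gamma(\sigma+it)}\Big(\frac xy\Big)^{it}dt.
\]
Two applications of Plancherel's theorem give
\[
\int_{|w|<2U}|J(\theta)|^2d\theta\ll U^{2\sigma}\int_0^\infty|\kappa(x)|^2\frac{dx}x\ll U^{2\sigma}\int_I|\ell(t)|^2|t|^{-2\sigma}dt.
\]
The resulting bound extends to unbounded $I$ by Fatou's lemma. We take $\sigma=\frac12$ on $1<|t|\le U$ and $\sigma=2$ on $|t|>U$. Summing over $\chi$ and using Lemma \ref{hux} on dyadic ranges, we get $O(Q^2U\LL^{k^2}\log2U+Q^2U^2\LL^{k^2-1})$.
\end{proof}

\subsection{Proof of Proposition \ref{second}}
Put $\LL=\log2N$. By Lemma \ref{coef}, the first sum in \eqref{energy} is $O(\LL^{k^2})$. For the second, orthogonality gives
\[
\V_l(q,\beta)=\frac1{\varphi(q)}\sum_{\chi'}\Big|\sum_{a\bmod q}\overline{\chi'}(a)S_l\Big(\frac aq+\beta\Big)\Big|^2,
\]
where $\chi'$ runs over the non-principal characters modulo $q$. Suppose that $\chi'$ is induced by a primitive character $\chi$ modulo $q_1>1$, and write $q=q_1r$. By \cite[Lemma 3.1.3]{Mi},
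\[
\sum_{a\bmod q}\overline{\chi'}(a)e\Big(\frac{an}q\Big)=\tau(\bar\chi)\sum_{d|(n,r)}d\,\mu(r/d)\bar\chi(r/d)\chi(n/d),\qquad|\tau(\bar\chi)|=\sqrt{q_1}.
\]
Put $\beta=y_l\theta$. Lemma \ref{coef} now shows that the sum over $a$ in the formula for $\V_l$ is at most
\[
\frac{\sqrt q}l\sum_{d|r}\sum_h|g_{d,l}(h)|\,\big|\Sigma(\chi,dhy_l(1-i\theta))\big|
\]
in modulus. By Cauchy's inequality,
\[
\V_l(q,\beta)\ll\sum_{\substack{q_1r=q\\q_1>1}}\frac{(rl)^\ve}{l^2}\frac{q_1}{\varphi(q_1)}\starsum_{\chi\bmod q_1}\sum_{d|r}\sum_h|g_{d,l}(h)|\,\big|\Sigma(\chi,dhy_l(1-i\theta))\big|^2.
\]

Fix $r$ and $l$, and restrict to $Q\le q_1<2Q$ and $U\le|1-i\theta|<2U$, where $Q$ and $U$ are powers of $2$. Then $\eta\ge\eta_0:=rQU\sqrt{y_l}$. So only the ranges with $\eta_0\le\frac12$ occur, and in particular $QU\le\sqrt N$. Moreover $1/(Q^2dhy_l)\le(rU/\eta_0)^2$. By Lemma \ref{add}, and since $d\beta=y_l\,d\theta$, such a range contributes to \eqref{energy} an amount
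\[
\ll\frac{\eta_0}{(rl)^{2-\ve}}\Big(\LL^{k^2}\frac{\log^2(2rU/\eta_0)}U+\LL^{k^2-1}\Big).
\]
As $Q$ varies, $\eta_0$ runs over a geometric progression bounded by $\frac12$. We sum first over $Q$, then over the $O(\LL)$ values of $U$, and finally over $r$ and $l$. The total is $O(\LL^{k^2})$. \qed

\section{Application of the Kuznetsov formula and the proof of Proposition \ref{third}}\label{S7}

We follow the method of \cite{RS}. For $X\ge1$, apply Lemma \ref{kuz} with $h(t)=h_T(t)\cos(t\log X)$. The function $g_T(t)=t\tanh(\pi t)h_T(t)$ satisfies $\int g_T=\|g_T\|_1\asymp T^2$ and $\|g_T''\|_1\ll1$, whence $\|\hat g_T\|_1\ll T$. By \eqref{bessel} with $\sigma=1$,
\[
\check h(x)\ll\min(T,x^2X)\le T^{2/3}(x^2X)^{1/3}.
\]
Hence
\begin{equation}\label{orth}
\sum_j\omega_jh_T(t_j)\lambda_j(m)\lambda_j(n)\cos(t_j\log X)=\delta_{m,n}\mathcal I(X)+O\big(T^{1+\ve}(mn)^\ve+n^{1/2}T^{2/3}(mnX)^{1/3}\big),
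\end{equation}
where $\mathcal I(1)\asymp T^2$ and $\mathcal I(X)\ll(\log X)^{-2}$ for $X>1$.

Let $\delta=1/100$ and $W(\xi)=\frac1{2\pi i}\int_{(2)}e^{w^2}\xi^{-w}dw/w$. This function decreases from $1$ to $0$, and it decays rapidly. Put
\[
\mathcal P_j=\sum_{n\le T^\delta}\frac{\lambda_j(n)}{n^{s_j}},\qquad
L_j=\sum_{m\le T^{1+2\delta}}\frac{\lambda_j(m)}{m^{s_j}}W\Big(\frac m{T^{1+\delta}}\Big).
\]
Moving the contour to $\Re w=-C$ and using the functional equation, we see that
\[
L_j-L(s_j,u_j)\ll_C(t_j/T^{1+\delta})^C+T^{-C}
\]
for every $C\geq2$. It therefore suffices to prove the proposition with $L_j$ in place of $L(s_j,u_j)$.

As in \eqref{power}, the Hecke relations give
\[
\mathcal P_j^k=\sum_{nl^2\le T^{4\delta}}\frac{A_1(n,l)\lambda_j(n)}{(nl^2)^{s_j}},\qquad
L_j\mathcal P_j^{k-1}=\sum_{ml^2\le T^{1+5\delta}}\frac{A_2(m,l)\lambda_j(m)}{(ml^2)^{s_j}}.
\]
Here $0\le A_i\le A$, and $A_i(n,1)\ge\frac12d_k(n)$ for $n\le T^\delta$. We multiply the second sum by the conjugate of the first, take real parts, and apply \eqref{orth} to each pair of terms $(m,l_2)$, $(n,l_1)$. In this application $X=(ml_2^2/nl_1^2)^{\pm1}\le T^{1+5\delta}$. If $m=n$ and $l_1\ne l_2$, then $\log X\gg T^{-2\delta}$. So, apart from the main terms with $(m,l_2)=(n,l_1)$, each pair gives $O(T^{4/3+7\delta})$. The coefficients of the pairs have sum $O(T^{1/2+5\delta})$. Thus
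\[
\Re\sum_j\omega_jh_T(t_j)L_j\mathcal P_j^{k-1}\overline{\mathcal P_j^k}=\mathcal I(1)\sum_{n,l}\frac{A_1(n,l)A_2(n,l)}{nl^2}+O(T^{11/6+12\delta})\gg T^2(\log T)^{k^2}.
\]
The same computation, with Lemma \ref{coef}, gives $\sum_j\omega_jh_T(t_j)|\mathcal P_j|^{2k}\ll T^2(\log T)^{k^2}$. H\"older's inequality completes the proof. \qed

\section{Proof of Theorem \ref{sieve}}

Write $\B(N)=MT+N+\min(MN,T\sqrt{MN})$. Note that $\B(\lambda N)\le\lambda\B(N)$ for $\lambda\ge1$.

\subsection{The upper bound}
In \S\ref{S4} take $\phi_j(\xi)=e^{-\xi^2}$, which is $\gg1$ on $[0,1]$. By duality it suffices to prove that $\int_0^1|B_1|^2\ll\B(N)$. Put $\mathcal N(g)=\#(\Lambda_g^*\cap R)$ and $\sigma=N/(MT)$. By Lemma \ref{thick}, it is enough to show that for $\Phi\in\D_2F$,
\begin{equation}\label{count}
\int_\X|\Phi|^2\mathcal N\ll\min(1+N/T,\;W),\qquad\text{where }W=1+2\sigma+\sqrt{N/M}.
\end{equation}

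The slopes $u_1/u_2$ of the vectors in $R$ lie in $[0,2/T]$. Two distinct primitive vectors of $\Lambda_g$ in $R$ have determinant at least $1$ in modulus, so their slopes differ by at least $1/N$. Hence $\mathcal N\le1+2N/T$. In view of \eqref{norms}, this gives the first bound.

For the second, we use the norm $\|u\|=\max(T|u_1|,M|u_2|)/\sqrt N$, in which $R$ has diameter at most $1$. Linearly independent vectors $u,v\in\Lambda_g$ satisfy
\begin{equation}\label{det}
1\le|\det(u,v)|\le2\sigma\|u\|\|v\|.
\end{equation}
If $\mu_1(g)\le\mu_2(g)$ are the successive minima of $\Lambda_g$, it follows that
\[
\mathcal N\ll(1+\mu_1^{-1})(1+\mu_2^{-1})\ll1+\sigma+\mu_1^{-1}.
\]
Now let $\mu\le1/W$. By \eqref{det}, each $\Lambda_g$ has at most two primitive vectors with $\|u\|\le\mu$. For $\|u\|\le\mu$ we also have
\[
u_2^2+T|u_1||u|\ll\mu^2N/M\le(\mu W)^2.
\]
Since $\Phi$ has mean zero on every closed horocycle, $P_\Phi(u)$ is at most the left side of \eqref{along}. Using \eqref{unfold} twice and then \eqref{norms}, we get
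\[
\int_{\mu_1\le\mu}|\Phi|^2\le\int_{\|u\|\le\mu}P_\Phi(u)\,du\ll(\mu W)^4\sum_{D\in\D_1}\int_{\|u\|\le\mu}P_{D\Phi}(u)\,du\ll(\mu W)^4.
\]
Summing over $\mu=2^{-\nu}/W$, $\nu\ge0$, gives $\int_\X|\Phi|^2\mu_1^{-1}\ll W$. This proves \eqref{count}.

\subsection{The lower bound: choice of parameters}
Replacing $M$ by $\min(M,T/100)$ changes $\B(N)$ by a bounded factor, so we assume that $M\le T/100$. The choice $a_n=\delta_{n,1}$ and Lemma \ref{weyl} give $\Delta\gg MT$, which suffices when $N\ll T$. If $N>MT^2$, then $\B(N)\asymp N$. In that case we take $a_n=\lambda_j(n)n^{-it_j}$ for one $j$ and use the second part of Lemma \ref{weyl}.

It remains to treat $N=KN_1$ with $100T\le N_1\le MT^2$, where $K$ is a large constant to be chosen at the end. If $N_1\le T^2/M$, put $q=1$ and $M_1=T^2/N_1$. Otherwise put $M_1=M$, and let $q$ be the largest power of $2$ not exceeding $\sqrt{MN_1}/T$. In both cases
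\begin{equation}\label{par}
M\le M_1\le\frac T{100},\qquad\frac{q^2T^2}{M_1}\le N_1,\qquad\frac{\varphi(q)MT^2}{M_1}\asymp\B(N_1).
\end{equation}

\begin{lemma}\label{chirp}
There are a number $\delta$ with $T^{-1/2}\ll\delta\le1/50$ and a smooth function $\kappa$, supported in $[-2\delta,2\delta]$, with $|\kappa|\le1$ and $\kappa'\ll T/M_1$, such that the integrals
\[
\mathcal J_m(t)=\int\kappa(v)\exp(-2itv-2imTe^{-v})\,dv
\]
satisfy, for $T\le t\le T+M$,
\[
|\mathcal J_1(t)|^2\gg\frac\delta{M_1}\gg\frac1T,\qquad\sum_{m\ne0,1}|m\,\mathcal J_m(t)|\ll T^{-2}.
\]
\end{lemma}
\begin{proof}
Let $C$ be a large absolute constant.

\textbf{Case I:} $M_1\ge C\sqrt T$. Take $\delta=2M_1/T$ and $\kappa(v)=\psi(v/2\delta)$. For $m=1$ the phase is stationary at $-\log(t/T)\in[-\delta/2,0]$. We use Lemma \ref{stat} on $[-\delta,\delta]$ and integrate by parts on the rest. This gives $|\mathcal J_1(t)|=\sqrt{\pi/t}+O(1/M_1)\gg T^{-1/2}$, as required.

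\textbf{Case II:} $M_1<C\sqrt T$. Take $\delta=1/(100M_1)$ and $\kappa(v)=\psi(v/2\delta)\exp(2iT(v+e^{-v}))$. Then $\kappa'\ll M_1+T\delta\ll T/M_1$, and
\[
|\mathcal J_1(t)|=\Big|\int\psi(v/2\delta)e^{-2i(t-T)v}dv\Big|\gg\delta.
\]

In both cases the integrand of $\mathcal J_m$ has the form $\psi(v/2\delta)e^{i\Theta(v)}$. For $m\ne0,1$ we have $|\Theta'|\asymp T|m|$, and the higher derivatives of $\Theta$ are $O(T|m|)$. Each integration by parts therefore gains a factor $(T|m|\delta)^{-1}\ll|m|^{-1}T^{-1/2}$, which proves the last claim.
\end{proof}

\subsection{The extremal sequence}
Put $x_0=\pi/(q^2T)$. Let $f(x)=\kappa(\log(x/x_0))$ for $x>0$ and $f(x)=0$ otherwise, and define
\[
a_n=S(n,1;q)\hat f(n)\qquad(n\in\Z).
\]
These are the Fourier coefficients of $\sum_a^*e(\bar a/q)f(x-a/q)$ on $\R/\Z$. The terms of this sum have disjoint supports, and $f'\ll T/(x_0M_1)\ll N_1$ by \eqref{par}. Hence Parseval's identity gives
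\begin{equation}\label{anorm}
\sum_n|a_n|^2\Big(1+\frac{n^2}{N_1^2}\Big)\ll\mathcal A:=\varphi(q)x_0\delta.
\end{equation}

The function $\pi_t(\bw_q)f$ is smooth and compactly supported, and its Fourier transform at $m$ is
\[
\int f(x)(qx)^{-1-2it}e\Big(-\frac m{q^2x}\Big)dx=q^{-1}(qx_0)^{-2it}\mathcal J_m(t).
\]
We evaluate $I_jf$ at the two sides of \eqref{flip} by means of \eqref{fourier}. (This is the Voronoi formula, derived as in \cite{MS}.) We then multiply by $e(\bar a/q)$ and sum over $a$. For $T<t_j\le T+M$ the result is
\[
\Big|\sum_{n\ne0}a_n\lambda_j(n)|n|^{it_j}\Big|=\frac1q\Big|\sum_{m\ne0}\lambda_j(m)|m|^{it_j}r_q(m-1)\mathcal J_m(t_j)\Big|\gg\frac{\varphi(q)}q\sqrt{\frac\delta{M_1}},
\]
by Lemma \ref{chirp}. Lemma \ref{weyl} and \eqref{par} now give
\begin{equation}\label{big}
\Big(\sum_{T<t_j\le T+M}\omega_j\Big|\sum_{n\ne0}a_n\lambda_j(n)|n|^{it_j}\Big|^2\Big)^{1/2}\gg\sqrt{\B(N_1)\mathcal A}.
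\end{equation}

Finally we truncate the sum over $n$, recalling that $\lambda_j(-n)=\pm\lambda_j(n)$ with a sign depending only on $j$. Let $Z\ge N_1$. By the upper bound already proved and \eqref{anorm}, the terms with $Z<|n|\le2Z$ contribute to the norm in \eqref{big} at most
\[
O\Big(\sqrt{\B(2Z)\mathcal A}\;\frac{N_1}Z\Big)=O\Big(\sqrt{\B(N_1)\mathcal A}\,\sqrt{\frac{N_1}Z}\Big).
\]
So all the terms with $|n|>KN_1$ contribute $O(K^{-1/2}\sqrt{\B(N_1)\mathcal A})$. None of the implied constants depends on $K$. If $K$ is large enough, \eqref{big} therefore remains true with the sum restricted to $|n|\le N$. By \eqref{LS} and \eqref{anorm}, the restricted norm is $O(\sqrt{\Delta(T,M,N)\mathcal A})$. Hence
\[
\Delta(T,M,N)\gg\B(N_1)\ge\B(N)/K,
\]
and the theorem is proved. \qed

\end{document}
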